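\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{conv}[thm]{Convention}

\def\co{\colon\thinspace}
\newcommand{\mb}[1]{\mathbb{#1}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\Map}{\mathrm{Map}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Ext}{\mathrm{Ext}}
\newcommand{\Tor}{\mathrm{Tor}}
\newcommand{\Alg}{\mathrm{Alg}}
\newcommand{\Spec}{\mathrm{Spec}}
\newcommand{\Spf}{\mathrm{Spf}}
\newcommand{\tmf}{\mathrm{tmf}}
\newcommand{\TMF}{\mathrm{TMF}}
\newcommand{\BPP}[1]{\mathrm{BP}\langle #1\rangle}

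\title{Strictly commutative refinements of $\E_3$-ring spectra,
elliptic cohomology, and topological automorphic forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A Lubin--Tate spectrum is known to carry just one $\E_k$-structure for
each $k$. We attach a Jacobian to any even Landweber exact $\E_3$-ring
spectrum with noetherian homotopy, regular height strata and trivial
Browder bracket. If the Jacobian is invertible, we show that the
$\E_3$-structure on the $p$-completion extends uniquely to an
$\E_\infty$-structure. The bound $3$ is independent of the height and
of the prime. Consequently every $\E_3$-realization of $p$-complete
elliptic cohomology is uniquely $\E_\infty$, $\E_3$-maps out of the
local sections of topological automorphic forms are automatically
$\E_\infty$, and every $\E_3$-form of $\BPP{n}$ is $p$-adically
$\E_\infty$ on a Zariski neighborhood of its point of height $n$.
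An appendix shows that $\TMF_1(3)^\wedge_2$ has only one
$\E_3$-structure.
\end{abstract}

\section{Introduction}\label{sec:intro}

The structures $\E_1,\E_2,\ldots$ interpolate between associative and
strictly commutative ring spectra. Passing to algebraic $K$-theory or
to topological cyclic homology lowers the index by one, so the position
of a ring in this hierarchy determines how much structure is available
in computations.

The basic spectra of chromatic homotopy theory can stop at intermediate
stages. The Brown--Peterson spectrum is $\E_4$ \cite{BM}, and according
to \cite{Lee} even $\E_{\max(5,2p-3)}$, but it is not $\E_\infty$
\cite{Law,Sen}. Hahn and Wilson \cite{HW} constructed $\E_3$-forms of
every $\BPP{n}$, and for $n\geq 4$ these are not $\E_\infty$ either
\cite{Law,Sen}. The first few stages are comparatively accessible,
because the relevant obstruction groups often vanish for reasons of
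parity. Strict commutativity usually comes from geometry. For instance,
Lawson and Naumann \cite{LN12,LN14} use elliptic curves with level
structure, and the resulting $\theta$-algebras, to construct
$\tmf_1(3)$ and its maps as $\E_\infty$-objects.

There is one well-known situation in which the hierarchy collapses.

\begin{thm}[{Goerss--Hopkins--Miller \cite{GH}, Ramzi \cite[Corollary 4.53]{Ram}}]
\label{thm:reminder}
For $1\leq k\leq\infty$, the homotopy multiplication on the Lubin--Tate
spectrum $E_n$ has an essentially unique refinement to an
$\E_k$-structure.
\end{thm}

This holds because the $K(n)$-local cooperations of $E_n$ are
pro-\'etale, so that the obstruction groups vanish. That reason
disappears as soon as a height stratum has positive dimension, as the
ordinary locus of a modular curve does. The goal of this paper is to
show that the hierarchy nevertheless collapses, at the third stage, for
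a large class of ring spectra of arbitrary height.

We call a $p$-local ring spectrum $R$ \emph{smooth} if $R_*$ is even,
noetherian and Landweber exact, and its height strata are regular. Let
$Q$ be the conormal module of the multiplication $R_*R\to R_*$; on each
stratum it restricts to a module of K\"ahler differentials. An
$\E_3$-structure gives a Browder bracket of degree $2$ on $R_*$, which
must vanish if the structure is to extend further. When it vanishes, we
construct a Frobenius-semilinear map
\[
\varphi\co Q/p\to Q/p,
\]
the \emph{Jacobian} of $R$. A smooth $\E_3$-ring is
\emph{nondegenerate} if its bracket vanishes and its Jacobian is
bijective at every geometric point of $\Spec(R_*/p)$.

\begin{thm}\label{thm:main}
Let $R$ be a nondegenerate $\E_3$-ring spectrum, and let
$4\leq k\leq\infty$.
\begin{enumerate}[i)]
\item The space of $\E_k$-structures on $R^\wedge_p$ extending its
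  $\E_3$-structure is contractible.
\item For every $p$-complete $\E_k$-ring spectrum $B$, the forgetful map
\[
\Map_{\E_k}(R^\wedge_p,B)\to\Map_{\E_3}(R^\wedge_p,B)
\]
is an equivalence.
\end{enumerate}
\end{thm}

Part ii) becomes false if $\E_3$ is replaced by $\E_2$
(Remark~\ref{rmk:sharp}).

In the main geometric examples, nondegeneracy turns out to be automatic
for \emph{every} $\E_3$-structure. Let $X$ be a Deligne--Mumford stack,
smooth over $\mb Z_p$, carrying a $p$-divisible group of dimension $1$
and height $n$ which is a universal deformation at each
$\overline{\mb F}_p$-point. Lurie's theorem \cite{Ell,Dav} provides a
presheaf $\cO$ of $p$-complete $\E_\infty$-rings on the affine \'etale
site of the $p$-completion of $X$. For modular curves this is elliptic
cohomology, and for the Shimura stacks of \cite{BL} it defines
topological automorphic forms. Write $X_{\geq t}\subseteq X_{\mb F_p}$
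for the locus where the formal group has height at least $t$.

\begin{thm}\label{thm:geometric}
Suppose that $X_{\geq n}$ is nonempty.
\begin{enumerate}[i)]
\item Each ring $\cO(V)$ is nondegenerate. In particular, an $\E_3$-map
  from $\cO(V)$ to a $p$-complete $\E_\infty$-ring is uniquely an
  $\E_\infty$-map.
\item Suppose that, for $1\leq t\leq n$, each connected component of
  $X_{\geq t}$ meets $X_{\geq n}$. Let $\mathcal A$ be any presheaf of
  $\E_3$-rings which is isomorphic to $\cO$ as a presheaf of homotopy
  ring spectra. Then the space of refinements of $\mathcal A$ to a
  presheaf of $\E_\infty$-rings is contractible.
\end{enumerate}
\end{thm}

The hypothesis of ii) holds for the moduli of elliptic curves with any
level structure prime to $p$. It also holds whenever $X_{\mb F_p}$ is
proper and the sheaf $\omega$ of invariant differentials is ample,
since $v_t$ must then vanish somewhere on each component of
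$X_{\geq t}$ for $t<n$. In the appendix we go on to show that
$\TMF_1(3)^\wedge_2$, and $\TMF_1(N)^\wedge_p$ for $N\geq4$ prime to
$p$, have exactly one $\E_3$-structure up to equivalence.

Theorem~\ref{thm:main} also applies where no $p$-divisible group is
given. Recall from \cite{LN14} that a generalized $\BPP{n}$ is a
complex orientable $p$-local ring spectrum with homotopy ring
$\mb Z_{(p)}[v_1,\ldots,v_n]$.

\begin{cor}\label{cor:bpn}
Let $n\geq1$ and let $R$ be any $\E_3$-ring spectrum which is a
generalized $\BPP{n}$. There is a homogeneous element $\delta\in R_*$,
congruent to a power of $v_n$ modulo $(p,\ldots,v_{n-1})$, such that
the $\E_3$-structure on $R[\delta^{-1}]^\wedge_p$ extends uniquely to
an $\E_\infty$-structure.
\end{cor}

These results concern periodic, $p$-complete spectra. They do not
determine the commutativity of $BP$ or of the connective spectra
$\BPP{n}$, and they say nothing about the cusps of modular curves.

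The closest earlier work is that of Ramzi \cite{Ram} and the
self-centrality of Lubin--Tate theory due to Burklund, Hahn, Levy and
Schlank \cite[Section 5.1]{BHLS}. The idea of gaining commutativity by
identifying a ring with its center is taken from there, where the
$K(n)$-localization of an $\E_3$-form of $\BPP{n}$ is also identified.
Our calculation of the enveloping algebra by iterated bar constructions
follows the pattern of \cite{BM,HW}; for $KU$ see \cite{Sto}.
Uniqueness of elliptic cohomology among $\E_\infty$-realizations is
treated in \cite{Dav2}, and our Jacobian condition is analogous to
Mochizuki's condition that a lift of Frobenius be ordinary \cite{Moc}.
The new mechanism is that the enveloping algebra, although large, has
\emph{perfect} fibers in characteristic $p$. This is enough to force
centrality, and it can be verified without assuming any structure
beyond $\E_3$.

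The paper is organized as follows. Section~\ref{sec:jacobian} computes
the enveloping algebra and defines the Jacobian.
Section~\ref{sec:construct} derives higher multiplications from
centrality. Section~\ref{sec:computation} computes enough of the
Jacobian of $MU$ to treat Lubin--Tate spectra at all of their points,
and then the spectra of Lurie. The results stated above are proved in
Section~\ref{sec:proof}. The appendix contains the uniqueness theorem
at height two.

\begin{conv}
We fix a prime $p$, and all spectra are $p$-local. Smash products are
not completed unless we say so. We set $v_0=p$ and
$I_t=(v_0,\ldots,v_{t-1})$. Prime ideals, regularity and differentials
of an evenly graded ring refer to the underlying ungraded ring.
\end{conv}

\section{The Jacobian of an $\E_3$-ring spectrum}\label{sec:jacobian}

\subsection{The cooperations}

\begin{defn}
A homotopy commutative ring spectrum $R$ is \emph{smooth} if $R_*$ is
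even, noetherian and Landweber exact, and the rings
\[
S_t=S_t(R)=(R_*/I_t)[v_t^{-1}],\qquad t\geq0,
\]
are regular.
\end{defn}

For such an $R$ we have $I_t=R_*$ for large $t$, so every prime of
$R_*$ lies in one of the strata $\Spec(S_t)$. The rings $R_*/I_t$ are
also regular, because a noetherian local ring is regular if its
quotient by a regular sequence is.

Put $k_0=\mb Q$ and $k_t=\mb F_p[v_t^{\pm1}]$ for $t>0$. Let $J$ be the
kernel of $R_*R\to R_*$ and let $Q=Q(R)=J/J^2$. There is a derivation
$d\co R_*\to Q$ given by $dr=\eta_R(r)-\eta_L(r)$.

\begin{lem}\label{lem:conormal}
Let $R$ be smooth. Then $Q$ is flat over $R_*$, the natural map
$\Lambda^*Q\to\Tor_*^{R_*R}(R_*,R_*)$ is an isomorphism, and $d$
induces isomorphisms
\begin{equation}\label{eq:omega}
\Omega_{S_t/k_t}\cong Q\otimes_{R_*}S_t .
\end{equation}
\end{lem}

\begin{proof}
By Landweber exactness, $R_*R$ is flat over $R_*$ and classifies strict
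isomorphisms between two copies of the formal group law. Its base
change to $S_t$ is therefore ind-\'etale over $S_t\otimes_{k_t}S_t$, by
Lazard's theorem on isomorphisms in constant height. Write
$N=L_{R_*R/R_*}\otimes^{\mb L}_{R_*R}R_*$ for the restriction of the
cotangent complex to the diagonal. It follows that
\[
N\otimes^{\mb L}_{R_*}S_t\simeq L_{S_t/k_t}.
\]
The ring $S_t$ is regular, hence ind-smooth over its prime field by
Popescu's theorem. For $t>0$ the element $dv_t$ generates a free
summand of $\Omega_{S_t/\mb F_p}$, split off by the Euler derivation
$r\mapsto\frac{|r|}{2}r$. Thus $L_{S_t/k_t}$ is a flat module in degree
zero for each $t$.

All derived fibers of the connective complex $N$ are therefore
concentrated in degree zero. As $R_*$ is noetherian, $N$ is a flat
module, namely $Q$. The transitivity sequence gives
$L_{R_*/R_*R}\simeq Q[1]$. The assertion about $\Tor$ is then Quillen's
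characterization of quasi-regular ideals \cite[Theorem 6.13]{Qui}.
\end{proof}

The first two assertions also hold for $R=MU$, where
$MU_*MU=MU_*[b_1,b_2,\ldots]$ and $Q$ is free on the $b_j$. In both
cases $Q[1/p]$ is generated by the elements $dr$.

\subsection{The enveloping algebra}

For the rest of this section, $R$ is either a smooth $\E_3$-ring or
$MU$. We use factorization homology over open subsets of $\mb R^3$,
with their standard framings, and its excision property \cite{AF}.
The \emph{enveloping algebra} of $R$ is the factorization homology of a
spherical shell,
\[
U=U(R)=\int_{\mb R^3\setminus\{0\}}R .
\]
It is an $\E_1$-ring, with the product $ab$ obtained by placing $a$
outside $b$. Left $U$-modules are the same as operadic
$\E_3$-$R$-modules \cite[Proposition 3.16]{Fr}. In particular $U$ acts
on $R$, and we write $\epsilon\co U\to R$ for the map $a\mapsto a\cdot1$.
A small ball in the shell gives a ring map $\iota\co R\to U$. We regard
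$U_*$ as an $R_*$-module by left multiplication through $\iota$. If $R$
is $\E_\infty$, then $U$ is the tensor $S^2\otimes R$.

Let $\Gamma^sQ\subseteq Q^{\otimes s}$ denote the symmetric tensors.
Since $Q$ is flat, these modules are flat and commute with base change.

\begin{prop}\label{prop:envelope}
\begin{enumerate}[i)]
\item The module $U_*$ has a natural exhaustive filtration
  $F_0\subseteq F_1\subseteq\cdots$ with
  $F_s/F_{s-1}\cong\Sigma^{2s}\Gamma^sQ$. In particular, it is even and
  flat over $R_*$.
\item It is a filtered $R_*$-coalgebra with counit $\epsilon$, whose
  associated graded is the coalgebra of symmetric tensors.
\item If $\Delta a=\sum a'\otimes a''$ and $\Delta b=\sum b'\otimes b''$,
  then $\Delta(ab)=\sum a'b'\otimes a''b''$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $T$ be the factorization homology of the product of a horizontal
annulus with the vertical line. The radial and vertical directions make
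$T$ an $\E_2$-ring. Filling in the annulus gives a map $T\to R$ which is
$\E_1$ for the vertical product. Cutting the annulus in half, and
cutting the shell along a horizontal plane, we obtain
\begin{equation}\label{eq:bar}
T\simeq R\wedge_{R\wedge R}R,\qquad U\simeq R\wedge_TR .
\end{equation}
The first is an equivalence of $\E_1$-rings. In each formula the two
module structures come from the same ring map, as one sees by including
each half of the annulus or shell in the corresponding solid half.

We construct K\"unneth spectral sequences by forming the relative smash
products of Whitehead towers. Since the Whitehead tower is a lax
symmetric monoidal functor, they are compatible with the product on $T$
and with the coproduct below.

By Lemma~\ref{lem:conormal}, the spectral sequence for $T$ has
$E^2$-term $\Lambda^*Q$. This is generated in filtrations at most one,
so the spectral sequence degenerates. Hence $T_*$ is flat over $R_*$,
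and so torsion-free. It is graded commutative, and therefore its odd
classes square to zero. We conclude that $T_*$ is the exterior
$R_*$-algebra on $\Sigma Q$, and the map $T_*\to R_*$ kills $\Sigma Q$
for reasons of degree. The $E^2$-term for $U$ is then
$\bigoplus_s\Sigma^{2s}\Gamma^sQ$. It lies in even total degrees, which
proves i).

Let $P$ be the factorization homology of a ball with two holes, one
above the other. Excision gives
\[
P\simeq R\wedge_TR\wedge_TR\simeq U\wedge_RU .
\]
The two actions of $R$ on $R\wedge_TR$ insert a ball above or below the
shell. Both balls lie outside the shell, so on homotopy both actions
are left multiplication through $\iota$. By flatness,
$P_*=U_*\otimes_{R_*}U_*$. The inclusion of a shell surrounding both
holes induces the canonical coproduct
\[
\Delta\co R\wedge_TT\wedge_TR\to R\wedge_TR\wedge_TR .
\]
On $E^2$-terms this is the usual coproduct on $\Tor^{T_*}(R_*,R_*)$,
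which proves ii).

Collars of the three boundary spheres give $P$ a left action of $U$
from the outside and a commuting right action of $U\wedge U$ from the
inside. In these terms $\Delta a=a\cdot1$ and
$b'\otimes b''=1\cdot(b'\otimes b'')$. Hence
\[
\Delta(ab)=a\cdot\Delta b
=\sum(a\cdot1)\cdot(b'\otimes b'')=\sum a'b'\otimes a''b''. \qedhere
\]
\end{proof}

Part ii) has the following consequences, which remain valid after any
base change $R_*\to C$. The primitives are $F_1\cap\ker\epsilon\cong
\Sigma^2Q$. The iterated reduced coproduct
\begin{equation}\label{eq:reduced}
\ker\epsilon\to(\ker\epsilon)^{\otimes s}
\end{equation}
has kernel $F_{s-1}\cap\ker\epsilon$, and it identifies $F_s/F_{s-1}$
with the symmetric $s$-fold tensors on the primitives.

Translating a small ball around the shell gives a map
$S^2_+\wedge R\to U$. For $r\in R_*$, let $\sigma(r)\in U_{|r|+2}$ be
the image of $r$ on the top cell. By the definition of the Browder
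bracket, $\sigma(r)$ acts on $R_*$ as $\pm\{r,-\}$.

\begin{lem}\label{lem:bracket}
The $\mb Q$-algebra $U_*[1/p]$ is generated by the elements $\iota(r)$
and $\sigma(r)$. If the bracket on $R_*$ vanishes, then $U_*$ is a
commutative $R_*$-bialgebra.
\end{lem}

\begin{proof}
The decompositions of $S^1$ and $S^2$ into hemispheres are compatible
with equation~(\ref{eq:bar}). They exhibit $\sigma(r)$ as the double
homology suspension of $\eta_R(r)-\eta_L(r)$, up to sign. Moreover
$\epsilon\sigma(r)=0$, so $\sigma(r)$ is the primitive corresponding to
$\pm dr$. By Proposition~\ref{prop:envelope}, iii) and
equation~(\ref{eq:reduced}), a product of $s$ primitives lies in $F_s$
and represents the symmetrization of their tensor product. These
symmetrizations, formed from the elements $dr$, span
$\Gamma^sQ[1/p]$ over $R_*[1/p]$. This proves the first claim.

A sphere passing outside a point of the shell and a sphere passing
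inside it differ in homology by a small sphere around that point. Apply
this in the configuration space of two points in the shell, first with
the point fixed and then with the point moving over $S^2$. We obtain
the following relations in $U_*[1/p]$:
\[
[\sigma(r),\iota(s)]=\pm\iota\{r,s\},\qquad
[\sigma(r),\sigma(s)]=\pm\sigma\{r,s\}.
\]
If the bracket vanishes, the torsion-free ring $U_*$ is therefore
commutative. In that case
$\epsilon(ab)=a\,\iota(\epsilon b)\cdot1=\epsilon(a)\epsilon(b)$, and
$\Delta$ is multiplicative by Proposition~\ref{prop:envelope}, iii).
\end{proof}

\subsection{Perfect fibers}

\begin{defn}
Suppose that the bracket on $R_*$ vanishes. The $p$th power map on the
commutative bialgebra $U_*/p$ preserves primitives. Its restriction to
them is the \emph{Jacobian} $\varphi\co Q/p\to Q/p$.

We say that $R$ is \emph{nondegenerate at} a prime $\mathfrak p\ni p$
if the semilinear extension of $\varphi$ to $Q\otimes_{R_*}k$ is
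bijective for one, hence every, perfect field $k$ containing the
residue field of $\mathfrak p$. A smooth $\E_3$-ring with vanishing
bracket is \emph{nondegenerate} if this holds for all such primes.
\end{defn}

The Jacobian is natural for $\E_3$-maps. We write $C(R)$ for the
quotient of $Q/p$ by the submodule generated by the image of $\varphi$.
This is a graded $R_*$-module. Where the fiber of $Q$ is
finite-dimensional, $R$ is nondegenerate precisely when the fiber of
$C(R)$ vanishes.

\begin{prop}\label{prop:perfect}
If $R$ is nondegenerate, then $p$ acts invertibly on the complex
$R_*\otimes^{\mb L}_{U_*}\ker\epsilon$.
\end{prop}

\begin{proof}
A complex over a noetherian ring vanishes if all of its derived fibers
do. Applying this to the cofiber of $p$, we reduce to showing that our
complex vanishes after base change to a perfect field $k$ of
characteristic $p$. Put $H=U_*\otimes_{R_*}k$. Since $U_*$ is flat, what
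we must prove is that $k\otimes^{\mb L}_Hk\simeq k$.

The relative Frobenius $H^{(p)}\to H$ is a map of bialgebras. By
equation~(\ref{eq:reduced}) it respects the filtrations, and on
$F_s/F_{s-1}$ it is $\Gamma^s$ of the map on primitives. The latter is
the linearization of $\varphi$, which is an isomorphism. Thus $H$ is a
perfect ring. Perfect algebras over a perfect ring are
$\Tor$-independent \cite[Lemma 3.16]{BS}, and the claim follows.
\end{proof}

\section{Constructing the multiplications}\label{sec:construct}

We recall the centralizer $Z(f)$ of a map $f\co A\to B$ of $\E_3$-rings
\cite[Section 5.3.1]{HA}. It is an $\E_3$-ring such that
$\Map_{\E_3}(Y,Z(f))$ is the fiber over $f$ of
$\Map_{\E_3}(Y\wedge A,B)\to\Map_{\E_3}(A,B)$. By
\cite[Theorem 5.3.1.30]{HA}, its underlying spectrum is
$\Hom_{U(A)}(A,B)$, and the canonical map $Z(f)\to B$ is restriction
along $\epsilon\co U(A)\to A$.

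We call $f$ \emph{central} if $Z(f)\to B$ is an equivalence. If all
maps $A\to B$ are central, then for every $Y$ restriction gives an
equivalence
\begin{equation}\label{eq:coproduct}
\Map_{\E_3}(Y\wedge A,B)\simeq\Map_{\E_3}(Y,B)\times\Map_{\E_3}(A,B).
\end{equation}

\begin{prop}\label{prop:central}
Let $R$ be nondegenerate and let $B$ be a $p$-complete $\E_3$-ring.
Assume either that the structure on $B$ extends to an $\E_4$-structure,
or that $B_*$ is torsion-free with vanishing bracket. Then every
$\E_3$-map $f\co R\to B$ is central.
\end{prop}

\begin{proof}
We first show that $U_*=U(R)_*$ acts on $B_*$ through the ring map
$f\epsilon$. If $B$ is $\E_4$, then $U(B)$ is $\E_2$. For
$a\in U(B)_*$ of even degree and $b\in B_*$ we then have
\[
a\cdot b=a\,\iota(b)\cdot1=\iota(b)\,a\cdot1=b\,\epsilon(a).
\]
In the second case, $\sigma(r)$ acts as $\pm\{f(r),-\}=0$. The claim
then holds rationally by Lemma~\ref{lem:bracket}, and integrally
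because $B_*$ is torsion-free.

Let $K$ be the fiber of $U\to R$, so that $K_*=\ker\epsilon$. By the
preceding paragraph,
\[
\mathrm{RHom}_{U_*}(K_*,B_*)\simeq
\mathrm{RHom}_{R_*}(R_*\otimes^{\mb L}_{U_*}K_*,B_*)
\]
in graded modules. On the right, $p$ is invertible on the source by
Proposition~\ref{prop:perfect}, while the target is derived
$p$-complete in each degree. Hence $\Ext_{U_*}(K_*,B_*)=0$. The
conditionally convergent universal coefficient spectral sequence gives
$\Hom_U(K,B)\simeq0$, as required.
\end{proof}

The passage from centrality to commutativity is formal.

\begin{lem}\label{lem:formal}
Work in the category of $p$-complete or of $K(n)$-local spectra, with
its localized smash product. Let $\mathcal N$ be a class of
$\E_3$-algebras, and let $\cC$ be the full subcategory of
$\E_3$-algebras spanned by the finite smash products of its members,
including the unit. Suppose that equation~(\ref{eq:coproduct}) holds
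for all $A\in\mathcal N$ and $Y,B\in\cC$. Let $4\leq k\leq\infty$.
\begin{enumerate}[i)]
\item The forgetful functor is an equivalence from the category of
  $\E_k$-algebras whose underlying $\E_3$-algebra lies in $\cC$ to the
  category $\cC$.
\item Let $A\in\mathcal N$, and let $B$ be any $\E_k$-algebra for which
  equation~(\ref{eq:coproduct}) holds for all $Y\in\cC$. Then
  $\Map_{\E_k}(A,B)\simeq\Map_{\E_3}(A,B)$.
\end{enumerate}
\end{lem}

\begin{proof}
The unit is initial in $\cC$, and iterating
equation~(\ref{eq:coproduct}) shows that the smash product is the
coproduct in $\cC$. That is, the symmetric monoidal structure on $\cC$
is cocartesian. For any such category the functor
$\Alg_{\E_j}(\cC)\to\cC$ is an equivalence for $1\leq j\leq\infty$
\cite[Proposition 2.4.3.9]{HA}. By Dunn additivity
\cite[Theorem 5.1.2.2]{HA}, $\E_j$-algebras in $\E_3$-algebras are
$\E_{3+j}$-algebras. Taking $j=k-3$ proves i).

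For ii), let $\cC_0\subseteq\cC$ consist of the smash powers of $A$.
Choose a small symmetric monoidal full subcategory $\mathcal D$ of
$\E_3$-algebras containing $A$ and $B$, and let
$i\co\cC_0\to\mathcal D$ be the inclusion. Equip presheaves with Day
convolution. The Yoneda embeddings $y$ and the left Kan extension $i_!$
are symmetric monoidal, so
\[
\Map_{\E_k}(A,B)\simeq\Map_{\Alg_{\E_j}}(i_!yA,yB)
\simeq\Map_{\Alg_{\E_j}}(yA,i^*yB).
\]
The presheaf $yA$ takes finite coproducts in $\cC_0$ to products, and
by hypothesis so does $i^*yB$. Presheaves with this property form the
closure of $\cC_0$ under sifted colimits. This closure is stable under
Day convolution, which is the coproduct there. By the result quoted
above, the last mapping space is therefore the space of maps of
presheaves $yA\to i^*yB$. This is $\Map_{\E_3}(A,B)$.
\end{proof}

\section{The Jacobian computation}\label{sec:computation}

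\subsection{Complex cobordism and Lubin--Tate spectra}

A Lubin--Tate spectrum of height $n$ has $Q/I_n=0$, so it is trivially
nondegenerate at its closed point. We need to know the same at its
points of lower height.

\begin{lem}\label{lem:MU}
In $Q(MU)/p$, the element $\varphi(b_j)$ is a unit multiple of
$b_{pj+p-1}$ modulo the submodule generated by the $b_i$ with
$i<pj+p-1$.
\end{lem}

\begin{proof}
By degree, it suffices to show that $\varphi(b_j)$ is nonzero after
base change along $MU_*\to\mb F_p$. The Thom isomorphism
$H\mb F_p\wedge MU\simeq H\mb F_p\wedge BU_+$ is an equivalence of
augmented $\E_\infty$-algebras. Taking the bar construction twice gives
\[
U(MU)_*\otimes_{MU_*}\mb F_p\cong H_*(B^2BU;\mb F_p)=H_*(BSU;\mb F_p).
\]
This is a polynomial ring, so its $p$th power map is injective.
\end{proof}

\begin{prop}\label{prop:LT}
A Lubin--Tate spectrum $E$, with its standard $\E_\infty$-structure, is
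nondegenerate. In fact $C(E)=0$.
\end{prop}

\begin{proof}
The ring $E$ is smooth and its bracket vanishes. As in \cite{CM}, there
is an $\E_4$-map $MU\to E$. Indeed, such a map is a nullhomotopy of
$B^4BU\to B^5GL_1(E)$ \cite{ACB}; the source $BU\langle6\rangle$ has
even cells, and the target has homotopy only in odd degrees.

The module $Q(E)$ is generated by the elements $dr$ for $r\in E_*$ and
by the images of the $b_j$. Let $M_j\subseteq Q(E)/p$ be generated by
all the $dr$ and by $b_1,\ldots,b_j$. It is finitely generated, because
$\Omega_{(E_*/p)/\mb F_p}$ is.

If $j+1$ is not a power of $p$, a polynomial generator $x_j\in MU_{2j}$
has Hurewicz image a unit multiple of $b_j$ modulo decomposables. Then
$dx_j$ is a unit multiple of $b_j$ modulo $b_1,\ldots,b_{j-1}$, and so
$M_j=M_{j-1}$. If $j=p^{i+1}-1$ with $i\geq1$, then
Lemma~\ref{lem:MU} shows that $b_j$ is a unit multiple of
$\varphi(b_{p^i-1})$ modulo $M_{j-1}$. By induction, $M_{p-1}$ surjects
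onto $C(E)$.

Thus $C(E)$ is a finitely generated graded $E_*$-module. If $n$ is the
height of $E$, equation~(\ref{eq:omega}) gives $Q(E)/I_n=0$.
Nakayama's lemma now shows that $C(E)=0$. The fibers of $Q(E)/p$ are
finite-dimensional by equation~(\ref{eq:omega}), so $E$ is
nondegenerate.
\end{proof}

\subsection{Completion at a point of top height}

The next result lets us control an $\E_3$-structure about which nothing
is known in advance. Compare \cite[Proposition 5.9]{BHLS}.

\begin{prop}\label{prop:completion}
Let $R$ be a smooth $\E_3$-ring. Suppose that $R_*/p$ is a finitely
generated ring, that $v_n$ is invertible in $R_*/I_n$, and that
$R_*/I_n$ is finite \'etale over $k_n$. For each connected component of
$\Spec(R_*/I_n)$ there is an $\E_3$-map $R\to E$ to a Lubin--Tate
spectrum of height $n$, with its standard structure, having the
following properties.
\begin{enumerate}[i)]
\item The map $R_*\to E_*$ is flat, and $\Spec(E_*/I_n)$ maps onto the
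  given component.
\item For $t\geq1$ it induces an isomorphism
  $Q(R)\otimes_{R_*}S_t(E)\cong Q(E)\otimes_{E_*}S_t(E)$.
\item The spectrum $E$ and the homomorphism $R_*\to E_*$ can be chosen
  to depend only on $R_*$ and its formal group.
\end{enumerate}
\end{prop}

\begin{proof}
We have $Q/I_n=0$ by equation~(\ref{eq:omega}). By
Proposition~\ref{prop:envelope}, i), the fiber $K$ of $U\to R$ is then
an $R$-module with flat homotopy and $K_*/I_nK_*=0$. The iterated
cofiber $K/(p,\ldots,v_{n-1})$ is thus contractible. Since $I_n$ maps
to zero in $K(n)_*R$, it follows that $K$ is $K(n)$-acyclic. Therefore
$\Hom_U(K,B)\simeq0$ for every $K(n)$-local $U$-module $B$, and all
maps from $R$ to $K(n)$-local $\E_3$-rings are central. By
Lemma~\ref{lem:formal}, the $\E_3$-structure on $L_{K(n)}R$ extends to
an $\E_\infty$-structure.

The homotopy of $L_{K(n)}R$ is the $I_n$-adic completion of $R_*$, and
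the given component determines a direct factor. The quotient of this
factor by $I_n$ is a graded field $\mb F[w^{\pm1}]$, where $\mb F$ is
finite and $|w|=2e$ with $e\mid p^n-1$. Lift $w$ to $R_*$ and adjoin an
$e$th root $u$ of it to the homotopy of the factor. This is an \'etale
extension of graded rings. \'Etale extensions of the graded homotopy
ring of an $\E_\infty$-ring lift uniquely and functorially to
$\E_\infty$-algebras \cite[Theorem 4.33]{HP}; let $E$ be the lift.

The ring $E_0$ is complete local with residue field $\mb F$, and its
maximal ideal is generated by the regular sequence of elements
$v_iu^{1-p^i}$ for $0\leq i<n$. So it carries the universal deformation
of the formal group over $\mb F$. We now use the Goerss--Hopkins--Miller
theorem in the form \cite[Theorem 5.0.2]{Ell}: the space of
$\E_\infty$-maps from a Lubin--Tate spectrum to a $K(n)$-local weakly
even periodic $\E_\infty$-ring is the set of maps of their coefficient
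rings and formal groups modulo $I_n$. It identifies $E$ with the
standard Lubin--Tate spectrum, by an equivalence whose effect on
homotopy is determined by the formal group. This gives iii).

Finally, $E_*$ is a completion of an \'etale $R_*$-algebra, which gives
i). Completion commutes with the formation of differentials for
finitely generated $\mb F_p$-algebras, so ii) follows from
equation~(\ref{eq:omega}).
\end{proof}

\subsection{Spectra associated with $p$-divisible groups}

We use Lurie's construction in the following form
\cite[Theorems 3.4.1 and 6.0.3]{Ell}. Let $G_0$ be a nonstationary
$p$-divisible group of dimension one over a noetherian $F$-finite
$\mb F_p$-algebra $A_0$. There is a weakly even periodic
$\E_\infty$-ring, the oriented deformation ring of $G_0$, whose $\pi_0$
is the classical universal deformation ring of $G_0$. It is functorial
for base change between such pairs $(A_0,G_0)$. The construction
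applies to any $G_0$ of dimension one over a perfect field. It also
applies to $A_0=A/p$ when $V=\Spf(A)$ is \'etale over the completion of
$X$; the classical deformation ring is then $A$, and the result is
$\cO(V)$ \cite{Dav}.

Over an algebraically closed field $k$, a $p$-divisible group of
dimension one and height $n$ is determined by the height $t$ of its
formal part. Its universal deformation ring is
\[
W(k)[[u_1,\ldots,u_{t-1},y_1,\ldots,y_{n-t}]],
\]
where the $u_i$ are the Lubin--Tate parameters of the formal part. It
follows that its oriented deformation ring is smooth. Examining closed
points, we see in the same way that each $\cO(V)$ is smooth and
satisfies the hypotheses of Proposition~\ref{prop:completion}.

\begin{prop}\label{prop:lurie}
If $X_{\geq n}$ is nonempty, each $\cO(V)$ is nondegenerate.
\end{prop}

\begin{proof}
Put $R=\cO(V)$. As $C(R)$ is graded and $R$ is weakly periodic,
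nondegeneracy at a prime of $R_*$ depends only on its image in
$\Spec(R_0)$. Let $x\co R_0\to k$ be a geometric point of height
$t\geq1$, with $p$-divisible group $G_x$. Functoriality gives an
$\E_\infty$-map $R\to R_x$ to the oriented deformation ring of $G_x$.

This map induces an isomorphism from the fiber of $Q(R)$ at $x$ to the
fiber of $Q(R_x)$ at the closed point. To see this, use
equation~(\ref{eq:omega}) to identify the dual of the first fiber with
the set of ring maps $R_0/I_t\to k[\varepsilon]/\varepsilon^2$ lifting
$x$. By the universal property of $R_0$, these are the deformations of
$G_x$ to $k[\varepsilon]/\varepsilon^2$ on which $I_t$ vanishes. The
same description applies to $R_x$.

Therefore $R$ is nondegenerate at $x$ if and only if $R_x$ is
nondegenerate at its closed point. Since we may enlarge $k$, this
condition depends only on $t$, and not on $V$ or $x$.

Now choose $V$ containing a point of height $n$, and let $\cO(V)\to E$
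be as in Proposition~\ref{prop:completion}. The ring $E_*$ has primes
of every height $1\leq t\leq n$, and $E$ is nondegenerate at them by
Proposition~\ref{prop:LT}. By Proposition~\ref{prop:completion}, ii),
$\cO(V)$ is nondegenerate at their images. Thus the condition holds for
every $t$.
\end{proof}

\section{Proof of the main results}\label{sec:proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We apply Lemma~\ref{lem:formal} in $p$-complete spectra, taking
$\mathcal N$ to be the class of $p$-completions of nondegenerate
$\E_3$-rings. Maps to a $p$-complete ring are unaffected by completing
the source. It is therefore enough to check that each object $B$ of
$\cC$ satisfies one of the hypotheses of
Proposition~\ref{prop:central}.

The unit is $\E_\infty$. Any other $B$ is the completion of a smash
product $B'=R_1\wedge\cdots\wedge R_m$ of nondegenerate rings. By
Landweber exactness, $B'_*$ is even and torsion-free. Rationally it is
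the tensor product of the Poisson algebras $(R_i)_*[1/p]$, and so its
bracket vanishes. The ring $B_*$ is the degreewise $p$-adic completion
of $B'_*$. It is torsion-free, and its bracket vanishes because it
vanishes modulo every power of $p$.

Part i) now follows from Lemma~\ref{lem:formal}, i). Part ii) follows
from Lemma~\ref{lem:formal}, ii) and the $\E_4$ case of
Proposition~\ref{prop:central}.
\end{proof}

Since Lemma~\ref{lem:formal}, i) is an equivalence of categories, any
diagram of $p$-completions of nondegenerate $\E_3$-rings also has a
contractible space of lifts to $\E_\infty$-rings.

\begin{proof}[Proof of Theorem~\ref{thm:geometric}]
Part i) is Proposition~\ref{prop:lurie} together with
Theorem~\ref{thm:main}. For ii), by the remark just made, it suffices
to prove that each $\mathcal A(V)$ is nondegenerate.

The graded rings $\pi_*\mathcal A(V)=\pi_*\cO(V)$ are the functions on
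the $\mb G_m$-torsor $Y$ associated with $\omega$ over the completion
of $X$. Write $Y_{\geq t}$ for the part over $X_{\geq t}$, and $Y_t$
for the part where the height is exactly $t$. The stack $Y_{\geq t}$ is
regular, and $Y_t$ is open and dense in it. For each point of height
$n$ in a chart $V$, Proposition~\ref{prop:completion} gives $\E_3$-maps
\[
\mathcal A(V)\to E\leftarrow\cO(V)
\]
which agree on homotopy. The resulting maps
$\Spec(E_*/I_t)\to Y_{\geq t}$ are flat. By hypothesis every connected
component of $Y_{\geq t}$ meets the image of one of them, and by
flatness that image contains its generic point. Consequently a section
of a vector bundle on $Y_{\geq t}$, or on $Y_t$, is zero as soon as all
of these pullbacks vanish.

The brackets on the rings $\pi_*\mathcal A(V)$ are biderivations
compatible with restriction, and they map to zero in each torsion-free
ring $E_*$. Suppose that they are divisible by $p^m$. Dividing by $p^m$
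and reducing modulo $p$ gives a section of the tensor square of the
tangent bundle of $Y_{\geq1}$ whose pullbacks all vanish. Hence the
brackets are divisible by $p^{m+1}$, and by induction they are zero.

Thus $\mathcal A$ has a Jacobian. By equation~(\ref{eq:omega}), the
Jacobians of $\mathcal A$ and $\cO$ restrict to Frobenius-semilinear
endomorphisms of the same vector bundle $\Omega_{Y_t/k_t}$. Their
difference is a section of a vector bundle on $Y_t$. By naturality and
Proposition~\ref{prop:completion}, ii), both pull back to the Jacobian
of $E$. So they agree on every stratum, and $\mathcal A(V)$ is
nondegenerate because $\cO(V)$ is.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:bpn}]
The $\E_3$-ring $L=R[v_n^{-1}]$ is smooth and has $L_*/I_n=k_n$. Let
$L\to E$ be the map of Proposition~\ref{prop:completion}. As $L_*$ is a
domain, the flat map $L_*\to E_*$ is injective, so the bracket on $L_*$
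vanishes.

For $1\leq t\leq n$, the graded $S_t(L)$-module
$C_t=C(L)\otimes_{L_*}S_t(L)$ is finitely generated. Let
$\mathfrak a_t\subseteq L_*$ be its annihilator. This is a homogeneous
ideal, and multiplication by $v_t$ is injective on
$L_*/\mathfrak a_t$. By flatness it is also injective on
$E_*/\mathfrak a_tE_*$. On the other hand $C_t\otimes S_t(E)=0$ by
Proposition~\ref{prop:LT}, so $E_*/\mathfrak a_tE_*$ vanishes after
inverting $v_t$. Hence $\mathfrak a_tE_*=E_*$, and in particular
$\mathfrak a_t\not\subseteq I_n$.

Since $L_*/I_n$ is a graded field, there is an element
$\delta_t\in\mathfrak a_t$ of degree zero which is congruent to $1$
modulo $I_n$. Put $\delta=v_n^N\prod_t\delta_t$, with $N$ so large that
$\delta\in v_nR_*$. Then $R[\delta^{-1}]$ is a localization of $L$ on
which all the $C_t$ vanish. It is nondegenerate, and
Theorem~\ref{thm:main} applies.
\end{proof}

\begin{rmk}\label{rmk:sharp}
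The number $3$ in Theorem~\ref{thm:main}, ii) cannot be lowered.
Consider the smooth $\E_\infty$-ring $R=KU\wedge\mb S[\mb Z]$, with
$R_0=\mb Z_{(p)}[x^{\pm1}]$. As $Q(KU)/p=0$, the map $U(KU)\to KU$ is a
mod-$p$ equivalence. Therefore
\[
U(R)_*/p\cong R_*/p\otimes KU_0(\mb{CP}^\infty)
\cong R_*/p\otimes C^0(\mb Z_p,\mb F_p).
\]
This has perfect geometric fibers, so $R$ is nondegenerate.

The unit $1+p$ defines a map $S^2\to B^2GL_1(KU^\wedge_p)$. It extends
over $\mb{CP}^\infty=B^2\mb Z$, because the target has homotopy only in
even degrees. This gives an $\E_2$-map $R^\wedge_p\to KU^\wedge_p$
sending $x$ to $1+p$. It has no $\E_\infty$-refinement, since
$\theta(x)=0$ and $\theta(1+p)\neq0$.
\end{rmk}

\appendix
\section{Appendix: Uniqueness at height two}

Theorem~\ref{thm:main} makes the $\E_\infty$ obstruction theory of
\cite{LN12,LN14} available for the study of $\E_3$-structures. Here is
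the outcome for modular curves.

\begin{thm}\label{thm:unique}
Let $R=\TMF_1(N)^\wedge_p$, where either $(N,p)=(3,2)$, or $N\geq4$ is
prime to $p$. Let $R'$ be an $\E_3$-ring which is isomorphic to $R$ as
a homotopy ring spectrum. Then the $\E_3$-structure on $R'$ extends
uniquely to an $\E_\infty$-structure, and $R'\simeq R$ as
$\E_\infty$-rings.
\end{thm}

We use the following result \cite[Proposition 3.3]{LN14}, in which
$K^\vee_*$ denotes $K(1)$-localized $K$-homology. Let $A$ and $B$ be
$K(1)$-local $\E_\infty$-rings whose $K_*^\vee$ is even and
$p$-adically complete. Suppose that $K_0^\vee A$ is the completion of
an ind-\'etale extension of its $\mb Z_p^\times$-invariants, that these
invariants are the completion of a smooth $\mb Z_p$-algebra, and that
$H^s_c(\mb Z_p^\times,K^\vee_*B)=0$ for $s>0$. Then
\begin{equation}\label{eq:theta}
\pi_0\Map_{\E_\infty}(A,B)\cong
\Hom_{\psi\text{-}\theta}(K_0^\vee A,K_0^\vee B).
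\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:unique}]
The ring $R$ is smooth and satisfies the hypotheses of
Proposition~\ref{prop:completion} with $n=2$. It is nondegenerate by
Proposition~\ref{prop:lurie}, as can be checked on an affine \'etale
cover of the modular curve. The scheme $\Spec(R_*/p)$ is connected and
has supersingular points. The argument for
Theorem~\ref{thm:geometric}, ii) therefore applies to the single ring
$R'$, with $\Spec(R_*/I_t)$ in place of $Y_{\geq t}$, and shows that
$R'$ is nondegenerate. By Theorem~\ref{thm:main} it is uniquely an
$\E_\infty$-ring.

We next construct an $\E_\infty$-equivalence
$g\co L_{K(2)}R'\to L_{K(2)}R$ which induces the given isomorphisms of
homotopy rings and formal groups. For $N\geq4$ both sides are finite
products of Lubin--Tate spectra, and \cite[Theorem 5.0.2]{Ell} provides
$g$. For $(N,p)=(3,2)$, adjoin a third root of unity and a cube root of
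$v_2$ to both sides, using \cite[Theorem 4.33]{HP}. This gives two
Lubin--Tate spectra with actions of $S_3$, whose homotopy rings are
$S_3$-Galois over those of the original spectra. The spaces of
$\E_\infty$-maps between Lubin--Tate spectra are discrete and
determined by formal groups. So the two are equivariantly equivalent,
and we obtain $g$ by taking homotopy fixed points.

Put $V=K^\vee_0R$ and $W=K_0^\vee L_{K(2)}R$. By Landweber exactness,
these rings, their $\mb Z_p^\times$-actions and the map $V\to W$ are
determined by the homotopy rings and formal groups. We may thus
identify them with the corresponding objects for $R'$, and then $g$
induces the identity of $W$. Modulo $p$, the map $V\to W$ is a flat
base change of the injection $S_1(R)\to S_1(L_{K(2)}R)$. Both rings are
$p$-complete and torsion-free, so $V\to W$ is injective. The operations
$\theta$ coming from $R$ and $R'$ agree on $W$ because $g$ is an
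$\E_\infty$-map, and hence they agree on $V$.

In the cases considered, the ordinary locus is a smooth affine formal
scheme. The rings $V$ and $W$ are the completed
$\mb Z_p^\times$-Galois extensions of $\pi_0L_{K(1)}R$ and
$\pi_0L_{K(1)}L_{K(2)}R$ which trivialize the formal group. So
equation~(\ref{eq:theta}) applies with $A=L_{K(1)}R'$ and with $B$
equal to either $L_{K(1)}R$ or $L_{K(1)}L_{K(2)}R$. The first case
realizes the identity of $V$ by an $\E_\infty$-equivalence
$f\co L_{K(1)}R'\to L_{K(1)}R$. The second shows that the two maps
$L_{K(1)}R'\to L_{K(1)}L_{K(2)}R$ defined by $f$ and by $g$ are
homotopic as $\E_\infty$-maps.

Both $R$ and $R'$ are $p$-complete and $E(2)$-local, so each is the
homotopy pullback of its $K(1)$- and $K(2)$-localizations. The
equivalences $f$ and $g$, together with the homotopy, therefore induce
an $\E_\infty$-equivalence $R'\simeq R$.
\end{proof}

\end{document}
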